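\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{goal}{Goal}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}

\title{Learning polynomial tessellations of the Boolean cube: Recovering cells from corrupted samples using volumes and centroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a partition of the Boolean cube $\{-1,1\}^n$ from labelled samples, a fraction $\eta$ of which have been replaced by an adversary. The $k$ cells are assumed to be pairwise separated by polynomials of degree $m$. Firstly, we give a polynomial-time algorithm whose error is $\eta$ times a polylogarithmic factor that does not depend on $n$, plus any prescribed $\eps$. It works for every distribution whose density with respect to the uniform distribution is bounded, and it does not need to know this distribution. To our knowledge, no polynomial-time algorithm with error even a fixed power of $\eta$ was known on the cube for $m\ge2$, even for two cells and uniform samples. Secondly, we show that the error bound can be certified without any assumption on the data. One step of the proofs parallels the principle that the volumes and centroids of Laguerre cells determine the cells. The main new ingredient is an efficient way to find, inside a dense subset of the cube, a large set on which all low-degree polynomials are anti-concentrated. As an application we recover anisotropic Laguerre tessellations of a high-dimensional box from corrupted samples.
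\end{abstract}

\section{Introduction}

This paper studies a problem in computational learning theory related to the inverse theory of Laguerre tessellations. A \emph{polynomial tessellation} of degree $m$ is a partition of $\{-1,1\}^n$ in which any two cells are separated by a polynomial of degree at most $m$. With two cells it is a polynomial threshold function. We have two goals:
\begin{itemize}
\item Goal 1 (learning problem): If a fraction $\eta$ of a labelled sample is corrupted, can the tessellation be recovered in polynomial time with an error close to $\eta$?
\item Goal 2 (certification problem): Can the error bound be guaranteed when the assumptions on the data are not trusted?
\end{itemize}
Section \ref{sec:problems} gives the precise formulations.

\paragraph{Motivation.}
Without noise, polynomial threshold functions can be learnt by linear programming. With adversarial noise, most efficient algorithms rely on the anti-concentration of polynomials under a continuous distribution. On the Boolean cube, a polynomial can vanish on most of the domain and take values on many different scales elsewhere. For this reason the cube has remained far behind Gaussian space, even for halfspaces.

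\paragraph{Previous work.}
The noise model is due to Bshouty, Eiron and Kushilevitz \cite{BEK}. For the uniform distribution on the cube there are three lines of work.
\begin{itemize}
\item Polynomial regression \cite{KKMS} achieves the optimal error for label noise up to $\eps$, but the exponent of $n$ in its running time grows with $1/\eps$.
\item Diakonikolas and Kane \cite{DK} treated polynomial threshold functions of any fixed degree, with an error that tends to zero with $\eta$, uniformly in $n$. Their rate comes from an iterated regularity argument and is far from polynomial. This is the closest earlier result for $m\ge2$.
\item Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV} gave the first fully polynomial-time algorithm for halfspaces ($m=1$, $k=2$). Its error is $\eta^c+\eps$ for a small constant $c>0$.
\end{itemize}

More is known for continuous distributions. For halfspaces see \cite{KLS,ABL,DKS}. For Gaussian polynomial threshold functions, the error $\eta^{\Omega(1/m)}$ of \cite{DKS} was improved to $O_{c,m}(\eta^{1-c})$, for every $c>0$, in \cite{DKKLZ}. That paper also cuts the domain into well-behaved pieces, but it does so using derivatives and Gaussian anti-concentration. For linear classifiers with $k$ classes and label noise, \cite{DIM} obtains error $\widetilde O(k^{3/2}\sqrt\eta)$ under Gaussian marginals, and \cite{DKM} obtains $\widetilde O(k\eta)$ under log-concave marginals. Functions of few linear forms, under distributions that are smooth with respect to the Gaussian, are treated in \cite{DIKM}. Goal 2 belongs to the testable learning framework of Rubinfeld and Vasilyan \cite{RV}.

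\paragraph{Contributions.}
\begin{itemize}
\item Goal 1: For every distribution on the cube with density at most $1/\sigma$, we achieve error $(m+\log\frac{k}{\sigma\eps})^{O(m)}\eta+\eps$ in time $(n^mk/\sigma\eps)^{O(1)}$ (Theorem \ref{thm:main}).
\item Goal 2: A variant either rejects the data or meets the same error bound, whatever the distribution. With high probability it accepts when the density is at most $1/\sigma$ (Theorem \ref{thm:test}).
\item Anti-concentration: Every subset of the cube of density $\alpha$ contains a large set on which polynomials of degree $2m$ are anti-concentrated, with constant $(m+\log\frac1\alpha)^{O(m)}$. We compute such a set for a sampled version of the measure (Proposition \ref{prop:core}).
\item Application: The bound of Goal 1 also holds for anisotropic Laguerre tessellations of $[0,1]^n$ (Theorem \ref{thm:box}).
\end{itemize}
The classifier that we output need not itself be a polynomial tessellation of degree $m$, and we do not remove the logarithmic factor.

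\paragraph{Methods.}
Bourne, Pearce and Roper \cite{BPR} proved that a Laguerre tessellation is determined by the volumes and centroids of its cells. They test the moments against the generators, and they recover the cells by maximising a concave function whose gradient is the mismatch of the moments. For two cells on the cube, the uniqueness argument goes back to Chow \cite{Chow}. One step of our proof parallels this idea: a mismatch of moments gives a descent direction, and the absence of a mismatch reveals corrupted data. Our task is to find regions where this is true quantitatively.

Several other ingredients are borrowed. Outlier removal with a determinant potential comes from \cite{BFKV,DV}, and filtering by polynomials from \cite{DKS}. Hashing coordinates into a few buckets appears in \cite{Peres}, and sampling dense sets by random subspaces in \cite{KR}. Our exposed points are related to the inference dimension of \cite{KLMZ}. The outer loop is smooth boosting \cite{Servedio,KLS}, applied to pairs of classes as in \cite{DIM,DKM}, with a deletion rule of local-ratio type \cite{BYE}. The new step is to run the determinant argument on random subcubes of polylogarithmic dimension, while removing sets that are defined by polynomials on the whole cube. This is what makes the approximation factor independent of $n$.

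\paragraph{Outline of the paper.}
Section \ref{sec:background} collects definitions and standard tools, and Section \ref{sec:problems} states the problems. Section \ref{sec:main} contains the main theorems and their proofs. Section \ref{sec:box} extends Goal 1 to a continuous domain, and Section \ref{sec:conclusions} lists what remains open.

\section{Background material}\label{sec:background}

\subsection{Polynomial tessellations}
Let $\X=\{-1,1\}^n$ with $n\ge2$, and let $\gamma$ be the uniform probability measure on $\X$. We write $\Pol_j$ for the space of real polynomials of degree at most $j$, regarded as functions on $\X$, and $[k]=\{1,\ldots,k\}$.

\begin{definition}[Polynomial tessellations]
A map $f:\X\to[k]$ is a \emph{polynomial tessellation of degree $m$} if, for all $i\ne j$, there is $p_{ij}\in\Pol_m$ that is positive on $f^{-1}(i)$ and negative on $f^{-1}(j)$.
\end{definition}

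The main example is $f(x)=\operatorname{argmax}_i p_i(x)$ with $p_i\in\Pol_m$ and ties resolved in favour of the smallest index. Since $\X$ is finite, ties can be removed by subtracting a small multiple of $i$ from $p_i$. The choice $p_i(x)=w_i-|x-x_i|^2$ gives a Laguerre tessellation. Replacing the Euclidean norm by a different ellipsoidal norm for each $i$ gives an anisotropic Laguerre tessellation.

\subsection{Link to volumes and centroids}
Map each $x$ to its vector of monomials of degree at most $m$. The cells of $\operatorname{argmax}_ip_i$ then become ordinary Laguerre cells, whose seeds are the coefficient vectors of the $p_i$. Let $\mu$ be a measure on the cells $i$ and $j$, and put $y=1$ on the first and $y=-1$ on the second. The functional
\[
v\mapsto\int yv\dd\mu,\qquad v\in\Pol_m,
\]
records the differences between the volumes and between the first moments of the two lifted cells. Testing it against the separating polynomial gives
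\begin{equation}\label{eq:key}
\int y\,p_{ij}\dd\mu=\int|p_{ij}|\dd\mu>0 .
\end{equation}
This is the mechanism behind the uniqueness theorem of \cite{BPR}. The identity \eqref{eq:key} is stable under noise only if $|p_{ij}|$ is not concentrated on a set of small $\mu$-measure.

\subsection{Standard tools}
Uniform random points $x,x'\in\X$ are \emph{$\rho$-correlated} if the pairs $(x_i,x_i')$ are independent and $\E\,x_ix_i'=\rho$ for all $i$.

\begin{theorem}[Two-function hypercontractivity; see \cite{OD}, Chapters 9 and 10]\label{thm:hyp}
If $x,x'$ are $\rho$-correlated and $|\rho|\le p-1\le1$, then for all $F_1,F_2:\X\to[0,\infty)$,
\[
\E\,F_1(x)F_2(x')\le\|F_1\|_{L^p(\gamma)}\|F_2\|_{L^p(\gamma)}.
\]
\end{theorem}

Negative $\rho$ reduces to positive $\rho$ by replacing $x'$ with $-x'$. We also use two counting facts. By Sauer's lemma, there are at most $(2^n+1)^{\dim\Pol_j}$ sets of the form $\{p>0\}$ with $p\in\Pol_j$. By Hoeffding's inequality, for a finite family $\mathcal F$ of events, $O(\xi^{-2}(Q+\log|\mathcal F|))$ independent trials estimate all their probabilities to within $\xi$, with probability at least $1-2^{-Q}$.

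\section{Statement of the problems}\label{sec:problems}

A probability measure $\Dist$ on $\X$ is \emph{$\sigma$-smooth} if $\Dist\le\gamma/\sigma$. Examples are the uniform distribution, with $\sigma=1$, and its conditioning on any event of probability at least $\sigma$.

An \emph{$\eta$-corrupted sample} of size $S$ is produced as follows. First, $S$ independent points are drawn from $\Dist$ and labelled by $f$; this is the \emph{clean sample}. An adversary, who sees these points and knows the algorithm, then replaces at most $\eta S$ of them by arbitrary elements of $\X\times[k]$.

\begin{goal}[Learning a tessellation]\label{goal:learn}
Let $\Dist$ be an unknown $\sigma$-smooth distribution and let $f$ be an unknown polynomial tessellation of degree $m$. From an $\eta$-corrupted sample, compute in polynomial time a classifier $h:\X\to[k]$ such that $\Dist(h\ne f)$ is nearly linear in $\eta$, uniformly in $n$.
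\end{goal}

An error of order $\eta$ is unavoidable in general, because the adversary can hide the difference between two tessellations that disagree with probability $\eta/2$.

For an arbitrary distribution $\mathcal E$ on $\X\times[k]$, let $\mathrm{err}(h)$ be the probability that $h(x)$ differs from the label of $x$. Let $\opt$ be the least error of a polynomial tessellation of degree $m$.

\begin{goal}[Certifying the error]\label{goal:test}
From independent samples of $\mathcal E$, either reject or compute a classifier whose error is nearly linear in $\opt$. Rejection should be unlikely if the marginal of $\mathcal E$ on $\X$ is $\sigma$-smooth.
\end{goal}

\section{Main results}\label{sec:main}

Throughout, $1\le m\le n$, $k\ge2$ and $\sigma,\eps\in(0,1]$. These parameters are given to the algorithms. The letter $C$ denotes an absolute constant that may change from line to line.

\begin{theorem}[Solution of Goal \ref{goal:learn}]\label{thm:main}
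There is a randomised algorithm with sample size and running time at most $(n^mk/\sigma\eps)^C$ that has the following property. For every $\sigma$-smooth $\Dist$, every polynomial tessellation $f$ of degree $m$ and every $\eta$, given an $\eta$-corrupted sample it outputs a classifier $h$ such that, with probability at least $0.99$,
\[
\Dist(h\ne f)\le\Big(m+\log_2\frac{k}{\sigma\eps}\Big)^{Cm}\eta+\eps .
\]
The classifier can be evaluated within the same time bound.
\end{theorem}

\begin{remark}[The uniform case]
The algorithm does not need to know $\eta$. If $\eta$ is known we may take $\eps=\eta$. For polynomial threshold functions of fixed degree under the uniform distribution, this gives error $\eta\log^{O(m)}(2/\eta)$ in time $(n^m/\eta)^{O(1)}$.
\end{remark}

\begin{theorem}[Solution of Goal \ref{goal:test}]\label{thm:test}
There is a randomised algorithm with the same sample size and running time such that, for every $\mathcal E$, the following hold with probability at least $0.99$.
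\begin{enumerate}[label=(\roman*)]
\item It either rejects or outputs $h$ with $\mathrm{err}(h)\le(m+\log_2\frac{k}{\sigma\eps})^{Cm}\opt+\eps$.
\item If the marginal of $\mathcal E$ on $\X$ is $\sigma$-smooth, it does not reject.
\end{enumerate}
\end{theorem}

\subsection{Parameters and simple sets}\label{sec:param}
Let $\ell_0$ be a large absolute integer constant, and define
\[
\tau=\lceil2k^2/\eps\rceil^{-1},\qquad \ell=\ell_0+m+\lceil\log_2(1/\sigma\tau)\rceil,\qquad Q=(n+1)^m2^\ell .
\]
The approximation factor $K$ is built from the constants
\begin{equation}\label{eq:constants}
\begin{gathered}
\Lambda=\ell^{30m},\qquad t=(10^5\Lambda)^4,\qquad K_1=20t,\qquad J=8K_1\ell,\\
\beta=\frac1{800J},\qquad K_2=\frac{800K_1^3}{\beta^2},\qquad K=16K_2 .
\end{gathered}
\end{equation}
Thus $K$ is an integer and $K\le\ell^{Cm}$.

We call a quantity \emph{polynomial} if it is at most $Q^C$, with $C$ independent of $\ell_0$. Since $\ell^m\le m^me^\ell\le Q^2$, the number $K$ is polynomial. Only finitely many exponents $C$ occur below. We choose $\ell_0$ last, so large that each polynomial quantity that occurs is at most $2^{Q/2}$. After this choice, $Q\le(n^mk/\sigma\eps)^C$ and $K+1\le(m+\log_2\frac k{\sigma\eps})^{Cm}$.

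Let $\phi(x)\in\{-1,1\}^D$ be the vector of multilinear monomials of degree at most $2m$, and put
\[
T=\lceil7D^2(Q^3+\ln(2D))\rceil .
\]

\begin{definition}[Simple sets]
A \emph{basic set} is a set $\{p>0\}$ with $p\in\Pol_{4m}$. A \emph{polyhedron} is an intersection of at most $3T+1$ basic sets. A \emph{simple set} is a set $P_0\setminus(P_1\cup\dots\cup P_J)$, where the $P_i$ are polyhedra, possibly empty.
\end{definition}

Since $\X$ is finite, the complement of a basic set is basic. By Sauer's lemma, the logarithm of the number of simple sets is polynomial.

All the computations below can be done in exact rational arithmetic. They consist of linear algebra, sorting, and tests of whether a quadratic form is positive semi-definite, which return a violating vector when it is not. Their inputs are moment matrices of polynomial bit size. Normalisations such as $\int q^2\dd\nu=1$ are only a notational convenience.

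\subsection{Two lemmas on removing outliers}

\begin{lemma}[Choice of a threshold]\label{lem:threshold}
Let $\mu,\nu$ be finite measures on $\X$ and let $F\ge0$. Let $\theta\ge0$ be the least number such that $\mu(F>\theta)\ge\nu(F>\theta)$. Then
\[
\int\min(F,\theta)\dd\mu\le\int F\dd\nu .
\]
\end{lemma}
\begin{proof}
Both sides of the defining inequality are right-continuous step functions of $\theta$ that vanish for large $\theta$, so the least number exists. For $0\le u<\theta$ we have $\mu(F>u)<\nu(F>u)$. Integrate over $u$.
\end{proof}

\begin{lemma}[Number of halving steps]\label{lem:halving}
Let $\mu_0\ge\mu_1\ge\cdots$ be measures on $\{-1,1\}^R$ of total mass at most $1$, all of whose non-zero point masses are at least $1/W$, where $W\ge1$. Call $i$ a \emph{halving step} if there is $c\in\mathbb R^R$ with
\[
\int(c\cdot z)^2\dd\mu_{i+1}(z)<\frac12\int(c\cdot z)^2\dd\mu_i(z).
\]
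There are at most $7R^2\ln(2RW)$ halving steps.
\end{lemma}
\begin{proof}
Let $M_i=\int zz^\top\dd\mu_i$ and $\lambda=R^{-2R}/W$. Choose a basis of the range of $M_i$ from the support of $\mu_i$. Its Gram matrix has determinant at least $1$ and trace at most $R^2$, so its eigenvalues are at least $R^{-2R}$. Hence every non-zero eigenvalue of $M_i$ is at least $\lambda$.

At a halving step we may assume that $c$ lies in the range of $M_i$, which contains the range of $M_{i+1}$. Then $c^\top M_ic\ge\lambda|c|^2$, and so
\[
c^\top(M_{i+1}+\lambda I)c\le\tfrac34\,c^\top(M_i+\lambda I)c .
\]
Since $M_{i+1}\preceq M_i$, the determinant of $M_i+\lambda I$ never increases, and it is multiplied by at most $3/4$ at each halving step. It always lies in $[\lambda^R,2^R]$. The number of halving steps is therefore at most $R\ln(2/\lambda)/\ln(4/3)\le7R^2\ln(2RW)$.
\end{proof}

In particular, consider a decreasing sequence of measures on $\X$ of mass at most $1$, with non-zero point masses at least $e^{-Q^3}$. Pushing it forward by $\phi$ shows that
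\begin{equation}\label{eq:T}
\text{at most $T$ steps reduce $\textstyle\int q^2$ by more than half for some $q\in\Pol_{2m}$.}
\end{equation}

\subsection{Anti-concentration inside a dense set}

This subsection does not use the training data. The algorithm samples from $\gamma$ by itself.

\begin{proposition}[Existence and construction of a core]\label{prop:core}
Let $Z$ be the complement of a union of at most $J$ given polyhedra. Let $\alpha\ge2^{-\ell}$ be given, with $\alpha\le\gamma(Z)\le2\alpha$. In polynomial time we can compute an intersection $P$ of at most $2T$ basic sets, and a measure $\nu$ on $A=Z\cap P$ with support of polynomial size, such that the following hold with probability at least $1-2^{1-Q}$.
\begin{enumerate}[label=(\roman*)]
\item $\nu(A)\ge1/2$.
\item If $q\in\Pol_{2m}$ and $\int q^2\dd\nu=1$, then $\nu(q^2>1/200)\ge1/K_1$.
\item Every simple set $B$ satisfies $\gamma(B)\ge\alpha\big(\nu(B)-1/(4K_1)\big)$.
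\end{enumerate}
\end{proposition}

\begin{proof}
We sample points in blocks. Within a block the points are almost pairwise independent, and yet polynomials on the block form a space of small dimension. The first property gives (ii) and the second gives (i).

\medskip\noindent\emph{Step 1: Blocks.}
Put $r=\ell^5$ and $N=\lceil16\Lambda/\alpha\rceil\le17\Lambda/\alpha$. Let $R\le\ell^{12m}$ be the number of multilinear monomials of degree at most $2m$ in $r$ variables. Since $m\le\ell$ and $\ell\ge\ell_0$,
\begin{equation}\label{eq:local}
\ln(2RN)\le\ell^2,\qquad 7R^2\ln(2RN)\le\Lambda .
\end{equation}
Choose $z^1,\dots,z^N\in\{-1,1\}^r$ with $|z^j\cdot z^{j'}|\le r/\ell$ for all $j\ne j'$. A uniformly random choice fails with probability at most $2N^2e^{-\ell^3/2}\le1/2$, so $Q$ attempts succeed with probability at least $1-2^{-Q}$.

A \emph{block} is generated from independent uniform indices $\pi(1),\dots,\pi(n)\in[r]$ and signs $\zeta_1,\dots,\zeta_n$. It consists of the points $x^1,\dots,x^N\in\X$ given by
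\[
x^j_i=\zeta_i\,z^j_{\pi(i)} .
\]
Each $x^j$ is uniform. For $j\ne j'$, the points $x^j,x^{j'}$ are $\rho$-correlated with $\rho=z^j\cdot z^{j'}/r$, and $|\rho|\le1/\ell$. Within a block, for every $q\in\Pol_{2m}$ there is $c\in\mathbb R^R$ such that
\begin{equation}\label{eq:restrict}
q(x^j)=c\cdot\tilde\phi(z^j)\qquad\forall\,j\in[N],
\end{equation}
where $\tilde\phi(z)\in\{-1,1\}^R$ is the vector of monomials of $z$.

Put $b=8DT$ and $\xi=2^{-\ell}/(80NbK_1)$. Draw $M$ independent blocks. For a suitable polynomial $M$, with probability at least $1-2^{-Q}$, the frequencies of all the events
\begin{equation}\label{eq:events}
\{x^j\in B\},\qquad\{x^j\in B,\ x^{j'}\in B'\}\qquad(B,B'\text{ simple},\ j\ne j')
\end{equation}
are within $\xi$ of their probabilities. We assume this from now on. Let $\hat\gamma$ give mass $1/(MN)$ to each of the sampled points, counted with multiplicity. Note that $MN\le e^{Q^3}$.

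\medskip\noindent\emph{Step 2: The algorithm.}
Start with $A=Z$ and repeat the following round.
\begin{enumerate}[label=(\alph*)]
\item Let $\Sigma=\int_A\phi\phi^\top\dd\hat\gamma$ and $A_1=A\cap\{\phi^\top\Sigma^+\phi\le b/\alpha\}$, where $\Sigma^+$ is the pseudo-inverse.
\item Call a sampled point $x^j\in A_1$ \emph{exposed} if some $q\in\Pol_{2m}$ satisfies
\[
q(x^j)^2>\sum_{j'\ne j,\ x^{j'}\in A_1}q(x^{j'})^2,
\]
where the sum is over the block of $x^j$. Write $\hat\gamma|_{A_1}=O+G$, where $O$ is the contribution of the exposed points and $G$ is the contribution of the others.
\item If $\int q^2\dd G\ge\frac1{10}\int_Aq^2\dd\hat\gamma$ for all $q\in\Pol_{2m}$, stop and return $A$ and $\nu=\hat\gamma|_A/\alpha$.
\item Otherwise take a violating $q$. Let $\theta\ge0$ be least such that $O(q^2>\theta)\ge G(q^2>\theta)$. Replace $A$ by $A_1\cap\{q^2\le\theta\}$.
\end{enumerate}
By Lemma \ref{lem:threshold}, the integral of $q^2$ against $\hat\gamma$ over the new set in (d) is at most
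\[
\int\min(q^2,\theta)\dd(O+G)\le2\int q^2\dd G<\frac15\int_Aq^2\dd\hat\gamma .
\]
By \eqref{eq:T}, step (d) is executed at most $T$ times. So the running time is polynomial and $A$ has the stated form. Property (iii) follows from \eqref{eq:events}, since $\xi\le\alpha/(4K_1)$.

\medskip\noindent\emph{Step 3: Proof of (i).}
We have $\int_A\phi^\top\Sigma^+\phi\dd\hat\gamma\le D$. By Markov's inequality, passing from $A$ to $A_1$ removes $\hat\gamma$-mass at most $D\alpha/b$. Over all the rounds this amounts to at most $\alpha/8$.

In step (d), at least half of the mass removed from $A_1$ is exposed. Fix a block, give each of its points mass $1/N$, and follow its retained points through all the rounds, removing them one at a time. A point that is exposed in $A_1$ stays exposed when other points are removed. By \eqref{eq:restrict}, its removal is a halving step for the corresponding measures on $\{-1,1\}^R$. By Lemma \ref{lem:halving} and \eqref{eq:local}, each block loses at most $\Lambda$ exposed points in step (d) during the entire algorithm. Hence step (d) removes total mass at most $2\Lambda/N\le\alpha/8$. Therefore
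\[
\hat\gamma(A)\ge\alpha-\xi-\alpha/4\ge\alpha/2 .
\]

\medskip\noindent\emph{Step 4: Proof of (ii).}
Let $A,A_1,G$ be as in the last round, and let $q\in\Pol_{2m}$ satisfy $\int_Aq^2\dd\hat\gamma=\alpha$. For a sampled point $x\in A_1$, the vector $\phi(x)$ lies in the range of $\Sigma$. The Cauchy--Schwarz inequality then gives $q(x)^2\le b$. Define
\[
F=\one_{A_1}\min(q^2,b),
\]
which equals $q^2$ at the sampled points of $A_1$. The sets $\{F>u\}$, $u\ge0$, are simple. Integrating \eqref{eq:events} over $u\in[0,b]$ gives $\int F\dd\gamma\le\alpha+b\xi\le2\alpha$. Also $\gamma(A_1)\le2\alpha$.

Put $p=1+1/\ell\le4/3$. By H\"older's inequality and by the definition of the set $\{F>t\}$, respectively,
\[
\int F^{p/2}\dd\gamma\le2\alpha,\qquad\int_{\{F>t\}}F^{p/2}\dd\gamma\le2\alpha\,t^{p/2-1}.
\]
We bound a minimum by the geometric mean and apply Theorem \ref{thm:hyp}. For $j\ne j'$ this gives
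\begin{equation}\label{eq:pair}
\E\Big[\one_{\{F(x^j)>t\}}\min\big(F(x^j),F(x^{j'})\big)\Big]\le(2\alpha)^{2/p}\,t^{1/2-1/p}\le16\alpha^2t^{-1/4}.
\end{equation}
The last inequality uses $(2\alpha)^{2/p-2}\le(2^\ell)^{2/\ell}=4$. The random variable in \eqref{eq:pair} equals
\[
\int_0^b\one_{\{F(x^j)>\max(t,u)\}}\one_{\{F(x^{j'})>u\}}\dd u .
\]
By \eqref{eq:events}, its average over the $M$ blocks is at most $16\alpha^2t^{-1/4}+b\xi$.

If $x^j\in A_1$ is not exposed, then $F(x^j)\le\sum_{j'\ne j}F(x^{j'})$. It follows that
\[
F(x^j)\le\sum_{j'\ne j}\min\big(F(x^j),F(x^{j'})\big).
\]
Summing over the points with $F>t$ that are not exposed, we obtain
\[
\int_{\{F>t\}}F\dd G\le N\big(16\alpha^2t^{-1/4}+b\xi\big)\le\frac{272\Lambda\alpha}{10^5\Lambda}+\frac\alpha{80}\le\frac\alpha{40}.
\]
The total mass of $G$ is at most $2\alpha+\xi\le3\alpha$, so the set $\{F\le1/200\}$ contributes at most $\alpha/40$ to $\int F\dd G$. By the stopping rule, $\int F\dd G\ge\alpha/10$. Hence the set $\{1/200<F\le t\}$ contributes at least $\alpha/20$, and its $G$-measure is at least $\alpha/(20t)$. Since $G\le\alpha\nu$, this proves (ii).
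\end{proof}

\subsection{Transferring anti-concentration to the data}

We cannot sample blocks from the training data. Instead we compare the data with a reference set $Z$, and we shrink $Z$ whenever the comparison fails.

\begin{proposition}[A good piece or a small set]\label{prop:piece}
Let $\mu$ be a given probability measure on $\X$, with support of polynomial size and with non-zero point masses at least $e^{-Q^3}$. In polynomial time, and with failure probability at most $(J+1)2^{2-Q}$, we can compute one of the following.
\begin{enumerate}[label=(\Alph*)]
\item A set $A'$ with $\mu(A')>0$, whose intersection with any basic set is simple, such that
\begin{equation}\label{eq:hyper}
\int_{A'}v^4\dd\mu\le K_2\Big(\int_{A'}v^2\dd\mu\Big)^2\qquad\forall\,v\in\Pol_m .
\end{equation}
\item A simple set $Z$ with $\gamma(Z)\le2^{1-\ell}$ and $\mu(Z)\ge3/4$.
\end{enumerate}
\end{proposition}

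\begin{proof}
Start with $Z=\X$ and repeat the following three steps, using fresh randomness each time. We analyse them on the event that all the random estimates are correct, and we abort if more than $J+1$ repetitions are needed.

\medskip\noindent\emph{Step 1: The core.}
Estimate $\gamma(Z)$ to within $2^{-\ell}/4$, with failure probability $2^{-Q}$. If the estimate is at most $\frac74\,2^{-\ell}$, return $Z$; then $\gamma(Z)\le2^{1-\ell}$. Otherwise let $\alpha$ be the estimate minus $2^{-\ell}/4$. Then $\alpha\ge2^{-\ell}$ and $\alpha\le\gamma(Z)\le2\alpha$. Obtain $A$ and $\nu$ from Proposition \ref{prop:core}.

\medskip\noindent\emph{Step 2: Filtering.}
Put $A'=A$. While some $q\in\Pol_{2m}$ satisfies
\[
\int_{A'}q^2\dd\mu>4K_1\int q^2\dd\nu,
\]
take the least $\theta\ge0$ with $\mu(A'\cap\{q^2>\theta\})\ge2K_1\nu(q^2>\theta)$, and remove $\{q^2>\theta\}$ from $A'$. By Lemma \ref{lem:threshold}, each removal reduces $\int_{A'}q^2\dd\mu$ by more than half. By \eqref{eq:T} there are at most $T$ removals. Hence $A'$ is the intersection of $Z$ with at most $3T$ basic sets. The parts removed from $A'$ are disjoint, so at the end
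\begin{equation}\label{eq:filter}
\nu(A\setminus A')\le\frac1{2K_1},\qquad\int_{A'}q^2\dd\mu\le4K_1\int q^2\dd\nu\quad\forall\,q\in\Pol_{2m}.
\end{equation}

\medskip\noindent\emph{Step 3: The lower bound.}
Suppose first that $\int_{A'}v^2\dd\mu\ge\beta\int v^2\dd\nu$ for all $v\in\Pol_m$. In this case return $A'$. Taking $v=1$ shows that $\mu(A')>0$. Proposition \ref{prop:core}(ii), applied to a multiple of $q=v^2$, gives
\[
\int v^4\dd\nu\le200K_1^2\Big(\int v^2\dd\nu\Big)^2 .
\]
Combining this with \eqref{eq:filter} and the definition of $K_2$ proves \eqref{eq:hyper}.

Otherwise there is $v\in\Pol_m$ with $\int v^2\dd\nu=1$ and $\int_{A'}v^2\dd\mu<\beta$. Put $B=A'\cap\{v^2>1/200\}$. By Proposition \ref{prop:core}(ii) and \eqref{eq:filter}, $\nu(B)\ge1/(2K_1)$. By Proposition \ref{prop:core}(iii) and Markov's inequality,
\[
\gamma(B)\ge\frac\alpha{4K_1}\ge\frac{\gamma(Z)}{8K_1},\qquad\mu(B)\le200\beta=\frac1{4J}.
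\]
Replace $Z$ by $Z\setminus B$, which removes one more polyhedron from $Z$, and go back to Step 1.

\medskip
After $J=8K_1\ell$ replacements we would have $\gamma(Z)\le e^{-\ell}$, and Step 1 would return $Z$. So there are at most $J$ replacements, and $\mu(Z)\ge3/4$ throughout.
\end{proof}

\subsection{Volumes and centroids separate the cells}

We can now prove a stable version of \eqref{eq:key}.

\begin{lemma}[Moment mismatch]\label{lem:mismatch}
Let $\mu$ be a probability measure on pairs $(x,y)\in\X\times\{-1,1\}$, and let $A'$ satisfy (A) for its marginal on $\X$. Let $u\in\Pol_m$ be an orthogonal projection of $y$ onto $\Pol_m$ in $L^2(\mu|_{A'})$. For $\theta\ge0$ define
\[
g_\theta=\one_{A'\cap\{u>\theta\}}-\one_{A'\cap\{u<-\theta\}} .
\]
Suppose that some $p\in\Pol_m$ satisfies $yp(x)>0$ outside a set of $\mu$-measure at most $1/K$. Then $\max_\theta\int yg_\theta\dd\mu\ge1/K$.
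\end{lemma}

\begin{proof}
All norms are with respect to $\mu|_{A'}$. Taking $v=1$ in \eqref{eq:hyper} gives $\mu(A')\ge1/K_2>1/K$. Therefore $\|p\|_2>0$, and we normalise so that $\|p\|_2=1$. By H\"older's inequality and \eqref{eq:hyper},
\[
\|p\|_1\ge\|p\|_2^3/\|p\|_4^2\ge K_2^{-1/2}.
\]
By the Cauchy--Schwarz inequality, the exceptional set contributes at most $K^{-1/2}$ to $\|p\|_1$. Hence
\[
\int_{A'}yp\dd\mu\ge K_2^{-1/2}-2K^{-1/2}=\tfrac12K_2^{-1/2}=:c .
\]
It follows that $\|u\|_2\ge c$. Rescaling $u$ does not change the family $(g_\theta)$, so we may assume that $\|u\|_2=1$ and $\int_{A'}yu\dd\mu\ge c$. Then
\[
\int_0^\infty\Big(\int yg_\theta\dd\mu\Big)\dd\theta=\int_{A'}yu\dd\mu\ge c .
\]
By Chebyshev's inequality the inner integral is at most $\theta^{-2}$, so the range $\theta>2/c$ contributes at most $c/2$. Some $\theta\le2/c$ therefore has $\int yg_\theta\dd\mu\ge c^2/4=1/K$.
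\end{proof}

The best $\theta$ can be found by trying $0$ and the values of $|u|$ on the support of $\mu$.

\subsection{Goal \ref{goal:learn}: The learning algorithm}\label{sec:algorithm}

Put $\delta=\tau/K$, so that $1/\delta$ is an integer. Define
\[
\chi(s)=\min\{1,\max\{0,1-s\}\},\qquad\psi(s)=\int_s^\infty\chi(u)\dd u .
\]
The function $\psi$ is convex and non-negative, $\psi(0)=1/2$, and
\begin{equation}\label{eq:smooth}
\psi(s+u)\le\psi(s)-\chi(s)u+u^2/2 .
\end{equation}
The algorithm maintains a measure $\omega$ on the $S$ sample points. Initially each point has mass $1/S$. It treats the pairs $i<j$ one after another, and it never resets $\omega$. For the current pair, put $y=1$ on the points labelled $i$ and $y=-1$ on the points labelled $j$. Start with $H=0$ and repeat the following.
\begin{enumerate}
\item Let $\mu=\chi(yH(x))\,\omega$ on the points labelled $i$ or $j$, and let $a$ be its total mass. If $a<\tau$, set $H_{ij}=H$ and $H_{ji}=-H$, and move to the next pair.
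\item Apply Proposition \ref{prop:piece} to the marginal of $\mu/a$ on $\X$. In case (A), compute the best function $g=g_\theta$ of Lemma \ref{lem:mismatch}.
\item If case (A) holds and $\int yg\dd\mu\ge a/K$, replace $H$ by $H+\delta g$ (an \emph{update}). Otherwise replace $\omega$ by $\omega-\mu$ (a \emph{deletion}).
\end{enumerate}
Finally, let $h(x)=i$ if $H_{ij}(x)>0$ for all $j\ne i$. There is at most one such $i$. If there is none, let $h(x)=1$.

\begin{lemma}[Running time and training error]\label{lem:boost}
Let $S$ be polynomial. The algorithm runs in polynomial time, and all its calls to Proposition \ref{prop:piece} succeed with probability at least $1-2^{-Q/2}$. Its output belongs to a fixed family $\mathcal H$ with $\log|\mathcal H|$ polynomial and independent of $S$. The fraction of sample points misclassified by $h$ is at most the total deleted mass plus $\eps/4$.
\end{lemma}

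\begin{proof}
Each deletion removes mass at least $\tau$, so there are at most $1/\tau$ deletions in all. For the current pair consider the convex fitting error
\[
\Phi=\int\psi(yH(x))\dd\omega,
\]
where the integral is over the points labelled $i$ or $j$. It starts at a value at most $1/2$, and deletions do not increase it. By \eqref{eq:smooth}, an update decreases it by at least $\delta a/K-\delta^2/2\ge\delta^2/2$. So there are at most $1/\delta^2$ updates for each pair.

The values of $\chi(yH)$ are multiples of $\delta$ in $[0,1]$. Hence the non-zero point masses of $\mu/a$ are at least $\delta^{1+1/\tau}/S\ge e^{-Q^3}$, as Proposition \ref{prop:piece} requires, and they have polynomial bit size. The number of calls is polynomial, which gives the bounds on the running time and the failure probability. The classifier $h$ is determined by a list of at most $k^2/\delta^2$ simple sets. This defines $\mathcal H$.

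If a point labelled $i$ is misclassified, then $H_{ij}(x)\le0$ for some $j$. Such a point has $\chi=1$ when the pair $\{i,j\}$ is completed. At that time these points have $\omega$-mass less than $\tau$, and $\omega$ only decreases afterwards. So the final $\omega$-mass of the misclassified points is at most $k^2\tau/2\le\eps/4$. The rest of their initial mass has been deleted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a polynomial sample size $S$ such that, with probability at least $1-2^{-Q}$, the clean sample estimates each of the following numbers to within $\tau/(8K)$: $\Dist(B)$ for every simple set $B$, and $\Dist(h\ne f)$ for every $h\in\mathcal H$. Assume this, and assume that all calls to Proposition \ref{prop:piece} succeed. These events hold together with probability at least $0.99$.

We claim that at every deletion the corrupted points have $\mu$-mass at least $a/K$. In case (A) this follows from Lemma \ref{lem:mismatch}, because $yp_{ij}(x)>0$ at every uncorrupted point labelled $i$ or $j$. In case (B) we have $\mu(Z)\ge3a/4$. The measure $\mu$ gives mass at most $1/S$ to each sample point, so the uncorrupted points in $Z$ have $\mu$-mass at most
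\begin{equation}\label{eq:small}
\Dist(Z)+\frac\tau8\le\frac{2^{1-\ell}}\sigma+\frac\tau8\le\frac\tau4\le\frac a4 .
\end{equation}
Hence the corrupted points have mass at least $a/2$. This proves the claim.

The corrupted points have initial mass at most $\eta$, and deleted mass is never restored. So the total deleted mass is at most $K\eta$. By Lemma \ref{lem:boost}, $h$ misclassifies at most a fraction $K\eta+\eps/4$ of the corrupted sample. It therefore misclassifies at most a fraction $(K+1)\eta+\eps/4$ of the clean sample. We conclude that
\[
\Dist(h\ne f)\le(K+1)\eta+\eps .
\]
The bounds on $K$ and $Q$ in Section \ref{sec:param} complete the proof.
\end{proof}

\subsection{Goal \ref{goal:test}: Certifying the error}

\begin{proof}[Proof of Theorem \ref{thm:test}]
Run the algorithm of Section \ref{sec:algorithm}, but reject as soon as case (B) occurs. Fix a polynomial tessellation $f^*$ of degree $m$ with $\mathrm{err}(f^*)=\opt$. Choose a polynomial $S$ such that, with probability at least $1-2^{-Q}$, the sample estimates the probabilities of all simple sets, and the errors of all classifiers in $\mathcal H\cup\{f^*\}$, to within $\tau/(8K)$. Assume this, and that all calls to Proposition \ref{prop:piece} succeed.
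\begin{enumerate}[label=(\roman*)]
\item If the algorithm does not reject, every deletion occurs in case (A). By Lemma \ref{lem:mismatch}, at least a fraction $1/K$ of the deleted mass is misclassified by $f^*$. The total deleted mass is therefore at most $K\opt+\tau/8$. Lemma \ref{lem:boost} gives $\mathrm{err}(h)\le K\opt+\eps$.
\item If the marginal is $\sigma$-smooth, then \eqref{eq:small} bounds the $\mu$-mass of all the sample points in $Z$. This contradicts $\mu(Z)\ge3a/4$, so case (B) does not occur. \qedhere
\end{enumerate}
\end{proof}

\section{Generalisation to anisotropic Laguerre tessellations of a box}\label{sec:box}

A real coordinate is an affine function of its binary digits. This allows us to pass from the cube to a box without increasing the degree.

\begin{theorem}[Learning tessellations of a box]\label{thm:box}
Let $\Dist$ be a probability measure on $[0,1]^n$ with Lebesgue density at most $1/\sigma$. Let $f=\operatorname{argmax}_{i\in[k]}p_i$, where the $p_i$ are polynomials of degree at most $m$ and ties are resolved in favour of the smallest index. From an $\eta$-corrupted sample we can compute, in time $((nm)^mk/\sigma\eps)^C$, a classifier $h$ such that, with probability at least $0.98$,
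\[
\Dist(h\ne f)\le\Big(m+\log_2\frac k{\sigma\eps}\Big)^{Cm}\eta+2\eps .
\]
\end{theorem}

The case $m=2$ includes the anisotropic Laguerre tessellations considered in \cite{BPR}. The anisotropy matrices do not need to be known.

\begin{proof}
Let $\bar x$ be obtained by truncating every coordinate of $x$ to $L$ binary digits. Encode these digits as a point $z\in\{-1,1\}^{nL}$. The law of $z$ is $\sigma$-smooth. Since $\bar x$ is an affine function of $z$, the map $z\mapsto f(\bar x)$ is a polynomial tessellation of degree $m$.

Let $x$ be uniform on the box, and truncate its coordinates one at a time. Fix $i<j$. As a function of the coordinate being truncated, $p_i-p_j$ either vanishes identically or has at most $m$ roots. Its sign can change only if that coordinate lies in one of at most $2m$ closed dyadic intervals of length $2^{-L}$. The signs of the $p_i-p_j$ determine $f$. A union bound therefore gives
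\[
\Dist\big(f(x)\ne f(\bar x)\big)\le k^2nm2^{-L}/\sigma .
\]
Let $S$ be the sample size of Theorem \ref{thm:main} in dimension $nL$. For $L=\lceil Cm\log_2(nmk/\sigma\eps)\rceil$ with $C$ large enough, the last bound is at most $\eps/(100S)$. So, with probability at least $0.99$, truncation changes no label in the clean sample. The encoded sample is then an $\eta$-corrupted sample for $z\mapsto f(\bar x)$.

Apply Theorem \ref{thm:main} and compose its output with the encoding. The encoding adds at most $\eps$ to the error. The time bound follows from the inequality $(\ln X)^m\le m^mX$ for $X\ge1$.
\end{proof}

\section{Conclusions and future directions}\label{sec:conclusions}

We have shown that polynomial tessellations of the Boolean cube can be learnt in polynomial time with an error that is nearly linear in the fraction of corrupted data. The approximation factor does not depend on the dimension, and it depends only polylogarithmically on the number of cells and on the density bound. We have not optimised the constants in \eqref{eq:constants}, and the algorithm is not practical as it stands.

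Two questions remain open. The first is whether the error $O_m(\eta)+\eps$ can be achieved on the cube in polynomial time for $m\ge2$. This would need pieces much smaller than those of Proposition \ref{prop:core}. To see why, let $Z$ be the set of points with exactly one negative coordinate among the first $\ell$. Its density is $\ell2^{-\ell}$. On any subset containing half of $Z$, one of the polynomials $1-x_i$ is non-zero on a positive fraction of the points that is at most $2/\ell$. So the constant $K_1$ must grow with $\ell$.

The second question is whether the same guarantee on the cube can be achieved by a classifier that is itself a polynomial tessellation of degree $m$.

\begin{thebibliography}{99}
\bibitem{ABL} P.~Awasthi, M.-F.~Balcan and P.~M.~Long. The power of localization for efficiently learning linear separators with noise. \emph{J. ACM} 63, 2017.
\bibitem{BYE} R.~Bar-Yehuda and S.~Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Ann. Discrete Math.} 25, 1985.
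\bibitem{BFKV} A.~Blum, A.~Frieze, R.~Kannan and S.~Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica} 22, 1998.
\bibitem{BPR} D.~P.~Bourne, M.~Pearce and S.~M.~Roper. Inverting Laguerre tessellations: Recovering tessellations from the volumes and centroids of their cells using optimal transport. arXiv:2406.00871, 2024.
\bibitem{BEK} N.~H.~Bshouty, N.~Eiron and E.~Kushilevitz. PAC learning with nasty noise. \emph{Theoret. Comput. Sci.} 288, 2002.
\bibitem{CKSV} G.~Chandrasekaran, A.~R.~Klivans, K.~Stavropoulos and A.~Vasilyan. A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244, 2025.
\bibitem{Chow} C.~K.~Chow. On the characterization of threshold functions. \emph{Symposium on Switching Circuit Theory and Logical Design}, 1961.
\bibitem{DIKM} I.~Diakonikolas, G.~Iakovidis, D.~M.~Kane and M.~Ma. Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264, 2026.
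\bibitem{DIM} I.~Diakonikolas, G.~Iakovidis and M.~Ma. Polynomial-time robust multiclass linear classification under Gaussian marginals. arXiv:2605.21428, 2026.
\bibitem{DK} I.~Diakonikolas and D.~M.~Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). \emph{STOC}, 2019. arXiv:1811.03491.
\bibitem{DKKLZ} I.~Diakonikolas, D.~M.~Kane, V.~Kontonis, S.~Liu and N.~Zarifis. Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs. \emph{STOC}, 2024. arXiv:2404.00529.
\bibitem{DKM} I.~Diakonikolas, D.~M.~Kane and M.~Ma. Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961, 2026.
\bibitem{DKS} I.~Diakonikolas, D.~M.~Kane and A.~Stewart. Learning geometric concepts with nasty noise. \emph{STOC}, 2018. arXiv:1707.01242.
\bibitem{DV} J.~Dunagan and S.~Vempala. Optimal outlier removal in high-dimensional spaces. \emph{J. Comput. System Sci.} 68, 2004.
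\bibitem{KKMS} A.~T.~Kalai, A.~R.~Klivans, Y.~Mansour and R.~A.~Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.} 37, 2008.
\bibitem{KLMZ} D.~M.~Kane, S.~Lovett, S.~Moran and J.~Zhang. Active classification with comparison queries. \emph{FOCS}, 2017.
\bibitem{KR} B.~Klartag and O.~Regev. Quantum one-way communication can be exponentially stronger than classical communication. \emph{STOC}, 2011.
\bibitem{KLS} A.~R.~Klivans, P.~M.~Long and R.~A.~Servedio. Learning halfspaces with malicious noise. \emph{J. Mach. Learn. Res.} 10, 2009.
\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{Peres} Y.~Peres. Noise stability of weighted majority. arXiv:math/0412377, 2004.
\bibitem{RV} R.~Rubinfeld and A.~Vasilyan. Testing distributional assumptions of learning algorithms. \emph{STOC}, 2023.
\bibitem{Servedio} R.~A.~Servedio. Smooth boosting and learning with malicious noise. \emph{J. Mach. Learn. Res.} 4, 2003.
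\end{thebibliography}

\end{document}
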